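\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Spectral dichotomy for entire potentials]
{The spectral dichotomy for one-frequency Schr\"odinger operators with entire potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $-d^2/dt^2+V(t,\theta+\alpha t)$ has at most countably many critical energies whenever $\alpha$ is irrational and $V$ is entire, for instance any trigonometric polynomial. On the lattice the same is true for every entire potential at all but countably many couplings, and for every analytic potential if only critical energies of acceleration one are counted. For entire potentials this excludes singular continuous spectrum at typical frequency and phase, with no genericity assumption on the potential.
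\end{abstract}

\maketitle

\section{Introduction}

This paper is about the energies that separate the metallic and the insulating phases of the quasiperiodic operators
\begin{equation}\label{lat}
(Hu)_n=u_{n+1}+u_{n-1}+\lambda v(\theta+n\alpha)u_n \quad\text{on } \ell^2(\Z)
\end{equation}
and
\begin{equation}\label{cont}
(Hu)(t)=-u''(t)+V(t,\theta+\alpha t)u(t) \quad\text{on } L^2(\R).
\end{equation}
Here $\T=\R/\Z$, the potentials $v:\T\to\R$ and $V:\T^2\to\R$ are analytic, $\lambda\in\R$, $\theta\in\T$, and $\alpha$ is irrational. Both operators are governed by analytic $\SL(2,\R)$ cocycles over $x\mapsto x+\alpha$. Following Avila \cite{A1}, an energy in the spectrum is called supercritical if the Lyapunov exponent $L$ is positive, subcritical if $L$ vanishes for all small imaginary shifts of the phase, and critical otherwise.

In their study of absolutely continuous spectral measures, Avila and Jitomirskaya \cite{AJ} stated the Spectral Dichotomy Conjecture: a typical operator \eqref{lat} is the sum of a localized part and an almost reducible part. Avila \cite{A1,A2} proved it by showing that a prevalent potential has no critical energies. His argument perturbs the potential in an infinite dimensional space, so it does not decide the question for a potential given in advance. A given operator might have a \emph{critical phase}, that is, uncountably many critical energies. This happens for the almost Mathieu operator $v(x)=2\cos2\pi x$ at $\lambda=1$, where the spectrum is singular continuous for typical phases.

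Our first theorem says that this never happens in the continuum when the potential is entire.

\begin{thm}\label{thm1}
Let $V$ extend holomorphically to $\C^2$ and let $\alpha$ be irrational. Then \eqref{cont} has at most countably many critical energies.
\end{thm}

\begin{rem}
The theorem covers $V(t,x)=\lambda\cos2\pi t+\mu\cos2\pi x$ for all $\lambda$ and $\mu$. This is the model of Fr\"ohlich, Spencer and Wittwer \cite{FSW}, of which the almost Mathieu operator is the tight-binding approximation. So the critical phase of that approximation is absent from the original model.
\end{rem}

On the lattice some couplings have to be excluded. We write $\|v\|_0=\max_\T|v|$.

\begin{thm}\label{thm2}
Let $v$ be entire and let $\alpha$ be irrational. For all but countably many $\lambda$, the operator \eqref{lat} has at most countably many critical energies. If $v$ is only holomorphic in $|\Im x|<Y$, the same holds for all but countably many $\lambda$ with $3+2|\lambda|\|v\|_0<e^{\pi Y}$.
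\end{thm}

A critical energy carries a positive integer, its acceleration (Section \ref{coc}), which is one for the almost Mathieu operator. For such energies the width of the strip plays no role.

\begin{thm}\label{thm3}
Let $v$ be any analytic potential and let $\alpha$ be irrational. For all but countably many $\lambda$, the operator \eqref{lat} has at most countably many critical energies of acceleration one.
\end{thm}

The spectral consequence is the following.

\begin{cor}\label{cor}
Let $\alpha$ be Diophantine, and let $H$ be as in Theorem \ref{thm1}, or as in Theorem \ref{thm2} with $\lambda$ not exceptional. For almost every $\theta$, the spectral measures of $H$ are purely absolutely continuous on $\{L=0\}$.
\end{cor}

On $\{L>0\}$, Anderson localization is known for almost every phase. For \eqref{lat} it holds at every Diophantine frequency \cite{GJ2}, and for \eqref{cont} at almost every frequency \cite{BKV}. Hence these operators have no singular continuous spectrum. In particular, \emph{for every trigonometric polynomial $V$ and almost every $(\alpha,\theta)$, the operator \eqref{cont} is the direct sum of a localized part and an absolutely continuous part.}

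\begin{rem}\label{limits}
Two things are not proved here. We do not show that critical energies are absent, only that they are too few to carry spectral measure. Also, when $Y<\infty$ we do not exclude critical phases of acceleration at least two at couplings outside the range of Theorem \ref{thm2}.
\end{rem}

\subsection{Further perspective}

For \eqref{cont}, the spectral type was understood in separate regimes. There is localization near the bottom of the spectrum at large coupling \cite{FSW}, absolutely continuous spectrum at high energy \cite{E}, and a transition between absolutely continuous and singular spectrum in the adiabatic limit \cite{FK}. We know of no earlier result that excludes singular continuous spectrum at all energies and all couplings. For \eqref{lat}, the subcritical and supercritical regimes are by now well understood \cite{AJ,A2,BG,GJ2}, so critical energies are what remains to be controlled for a given potential.

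We start from Avila's observation \cite{A1} that critical parameters are zeros of locally defined analytic functions. A critical phase can only occur when one of these functions vanishes identically. The difficulty is that the function is defined only on a small set, bounded by the parameters at which corners of the complexified Lyapunov exponent collide.

We turn its vanishing into the statement that a certain finite dimensional cocycle has an almost invariant section. We then prove that this property continues through such collisions (Theorem \ref{cont-thm}). It can thus be carried to high energy or to zero coupling, where it is visibly false.

The finite dimensional cocycle is a version of the dual center of Ge and Jitomirskaya \cite{GJ1} and of Li, Wang, You and Zhou \cite{LWYZ}. The relation between its exponents and the corners is the multiplicative Jensen formula of \cite{GJYZ}; see also \cite{HS}. We need both for general $\SL(2,\C)$ cocycles and give a short direct construction. Bounding the number of resonances by Lagrange interpolation goes back to \cite{J}, and has recently been used in \cite{GJ2}. Spreading exponential smallness by subharmonicity is classical in approximation theory. The new step is Lemma \ref{restore}, which recovers a fixed exponential rate after each such spreading.

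\section{Preliminaries}

Throughout, $\alpha$ is a fixed irrational, $e_k(x)=e^{2\pi ikx}$ and $\rho=e^{2\pi i\alpha}$. The supremum norm on the strip of half-width $\eta$ is $\|\cdot\|_\eta$.

\subsection{Cocycles}\label{coc}

Let $A$ be a $1$-periodic holomorphic map from $\{|\Im x|<Y\}$ to $\SL(2,\C)$, where $0<Y\le\infty$. Put
\[
L(A,y)=\lim_{n\to\infty}\frac1n\int_\T\ln\|A(x+iy+(n-1)\alpha)\cdots A(x+iy)\|\,dx
\]
and $L(A)=L(A,0)$. We use the following facts from \cite{A1}; continuity comes from \cite{BJ,JKS}.

\begin{enumerate}
\item $L(A,y)$ is continuous in $(A,y)$. As a function of $y$ it is convex and piecewise affine, with slopes in $2\pi\Z$.
\item If $L(A,y)>0$, then $A(\cdot+iy)$ is uniformly hyperbolic if and only if $L(A,\cdot)$ is affine near $y$.
\item If $A(\cdot+iy)$ is uniformly hyperbolic, there is a continuous $B:\T\to\SL(2,\C)$ with
\begin{equation}\label{diag}
B(x+\alpha)^{-1}A(x+iy)B(x)=\diag(\mu(x),\mu(x)^{-1}),\qquad L(A,y)=\int_\T\ln|\mu|>0,
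\end{equation}
and the slope at $y$ is $-2\pi\deg\mu$. Uniform hyperbolicity is an open condition. Where it holds, the slope is locally constant and $L$ is pluriharmonic in any holomorphic parameter.
\end{enumerate}

The \emph{turning points} $y_j$ of $A$ are the corners of $L(A,\cdot)$. A corner where the slope jumps by $2\pi n$ is listed $n$ times. We call $A$ \emph{balanced} if it is uniformly hyperbolic on $\T$ and the slope at $y=0$ is zero. In that case $L(A,y)\ge L(A)>0$ for all $y$, no turning point is $0$, and
\begin{equation}\label{jensen}
L(A,b)+L(A,-b)=2L(A)+2\pi\sum_{|y_j|<b}(b-|y_j|).
\end{equation}

If $A$ is real on $\T$, then $L(A,\cdot)$ is even. Its right derivative at $0$ is $2\pi\omega$, where $\omega\ge0$ is the \emph{acceleration}. If $L(A)=0$, the cocycle is \emph{subcritical} when $\omega=0$ and \emph{critical} when $\omega\ge1$.

\subsection{Schr\"odinger operators}\label{schr}

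For \eqref{lat} we set
\[
A_p(x)=\begin{pmatrix}E-\lambda v(x)&-1\\1&0\end{pmatrix},\qquad p=(E,\lambda)\in\C^2,\qquad P=\{\Im E>\|v\|_0|\Im\lambda|\}.
\]
For \eqref{cont} we set $p=E\in\C$ and $P=\{\Im E>0\}$, and let $A_p(x)$ be the transfer matrix of $-u''+V(t,x+\alpha t)u=Eu$ from $t=0$ to $t=1$. We write $L(p,y)$, $L(p)$ and $y_j(p)$ for the corresponding objects. In both cases $P$ is convex and $L(\bar p,y)=L(p,-y)$. For real $p$, the energy is in the spectrum exactly when $A_p$ is not uniformly hyperbolic.

\emph{For $p\in P$ the cocycle $A_p$ is balanced.} On the lattice, $m\mapsto E-\lambda v(x)-1/m$ preserves the upper half-plane, and two steps map it into a compact subset. This gives uniform hyperbolicity, with unstable vector $(m(x),1)$ and multiplier $\mu=m$. Since $\Im m>0$, the degree is zero. In the continuum, the Riccati flow $m'=V-E-m^2$ maps the lower half-plane strictly into itself. The multiplier is $\exp\int_0^1m\,dt$, again of degree zero.

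\subsection{Subcritical energies and absolutely continuous spectrum}

Let $N$ be the integrated density of states. It is continuous, and a Borel set of zero $dN$-measure has zero spectral measure for almost every $\theta$. The next lemma is standard.

\begin{lemma}\label{ac}
If $\alpha$ is Diophantine, then for almost every $\theta$ the spectral measures of $H$ are absolutely continuous on the set of subcritical energies.
\end{lemma}

\begin{proof}
Twice the fibered rotation number is $\pm N(E)$ modulo $1$ (see \cite{JM} for the continuum), and $N$ sends $dN$ to Lebesgue measure. So the rotation number is Diophantine with respect to $\alpha$ for $dN$-almost every $E$. If such an $E$ is subcritical, the cocycle is almost reducible \cite{A2}, hence reducible to a constant rotation \cite{E,H}. All solutions are then bounded, for every $\theta$. By subordinacy theory \cite{G}, the singular part of the spectral measures gives no weight to these energies. The other subcritical energies form a $dN$-null set.
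\end{proof}

Countable sets are $dN$-null, so Corollary \ref{cor} follows from Lemma \ref{ac} and Theorems \ref{thm1} and \ref{thm2}.

\subsection{Degenerate critical points}\label{deg}

Let $p_0$ be a real critical parameter with acceleration $\omega$. Choose $b>0$ such that $L(p_0,y)=2\pi\omega|y|$ for $|y|\le2b$. For complex $p$ near $p_0$, the cocycles $A_p(\cdot\pm ib)$ are uniformly hyperbolic with slopes $\pm2\pi\omega$. Therefore
\[
h(p)=\tfrac12\bigl(L(p,b)+L(p,-b)\bigr)-2\pi\omega b
\]
is pluriharmonic near $p_0$, and $h(\bar p)=h(p)$. It follows that $h=\Re\Phi$ for a holomorphic $\Phi$ that is real at real points. For $p\in P$ near $p_0$ there are exactly $2\omega$ turning points in $(-b,b)$, and \eqref{jensen} gives
\begin{equation}\label{h}
h(p)=L(p)-\pi\sum_{|y_j(p)|<b}|y_j(p)|.
\end{equation}
We call $p_0$ \emph{degenerate} if $\Phi\equiv0$.

\begin{lemma}\label{count}
For \eqref{cont}, the nondegenerate critical energies form a countable set. For \eqref{lat}, they form a countable set for all but countably many $\lambda$.
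\end{lemma}

\begin{proof}
Let $p$ be a real point near $p_0$ that is critical with the same acceleration $\omega$. The slopes of $L(p,\cdot)$ at $0^+$ and at $b$ agree, so $L(p,b)=2\pi\omega b$ and $\Phi(p)=0$. Hence, for each $\omega$, the nondegenerate critical points of acceleration $\omega$ are covered by countably many zero sets of functions $\Phi\not\equiv0$, each defined on a disc or a bidisc. On a disc such a zero set is countable. On a bidisc, $\Phi(\cdot,\lambda)\not\equiv0$ for all but countably many $\lambda$.
\end{proof}

\section{Estimates on the dynamics}\label{dyn}

This section concerns cocycles of arbitrary size and does not use the operators.

\subsection{Rational approximations}

The letter $q$ denotes a denominator of a continued fraction approximant of $\alpha$. Thus $\|k\alpha\|_{\R/\Z}\ge1/(2q)$ for $0<|k|<q$. All scales below have the form $K=\lfloor tq\rfloor$ with $t>0$ fixed, and all asymptotics refer to $q\to\infty$.

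\begin{lemma}\label{lagr}
Let $J$ be the union of a fixed number of disjoint blocks of $2K+1$ consecutive integers, and suppose that $J$ has diameter less than $q$. Then every polynomial $Q$ of degree less than $\#J$ satisfies
\[
\max_{|z|=1}|Q(z)|\le e^{o(q)}\max_{j\in J}|Q(\rho^j)|,
\]
uniformly in $J$ and $Q$.
\end{lemma}

\begin{proof}
For $\epsilon>0$, the function $\ell_\epsilon(z)=\ln\max(|1-z|,\epsilon)$ is continuous on the unit circle and has mean $O(\epsilon)$. Unique ergodicity, applied to each block, gives $\sum_{j\in J}\ell_\epsilon(z\rho^{-j})=O(\epsilon q)+o(q)$ uniformly in $z$. This bounds the numerators $\prod_{j\ne i}|z-\rho^j|$ in the Lagrange formula by $e^{O(\epsilon q)+o(q)}$.

The $l$-th nearest node on either side of $\rho^i$ is at distance at least $l/q$ from it. So $\sum_{j\ne i}\ln|\rho^i-\rho^j|$ differs from $\sum_{j\ne i}\ell_\epsilon(\rho^{i-j})$ by at most $2\sum_{l\le\epsilon q}\ln(\epsilon q/l)\le2\epsilon q$. The denominators are therefore at least $e^{-O(\epsilon q)-o(q)}$. Since $\epsilon$ is arbitrary, the lemma follows.
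\end{proof}

\subsection{Resonances}

Let $M_p(\varphi)\in\mathrm{GL}(D,\C)$ be $1$-periodic in $\varphi$, and holomorphic in $(p,\varphi)$ for $p$ in an open subset of $\C^d$ and $\varphi$ in a neighborhood of $|\Im\varphi|\le\eta$. On $L^2(\T,\C^D)$, with norm $\|\cdot\|$, define
\[
T_pf(\varphi)=M_p(\varphi)f(\varphi+\alpha),\qquad T_p^nf(\varphi)=M_p^{(n)}(\varphi)f(\varphi+n\alpha)\quad(n\in\Z).
\]
Let $\cE_K$ be the space of trigonometric polynomials of degree at most $K$, let $\Pi_K$ be the orthogonal projection onto it, and put
\[
\sigma_p(K)=\min\{\|T_pf-f\|:\ f\in\cE_K,\ \|f\|=1\}.
\]
This is nonincreasing in $K$. We say that the family is \emph{resonant on $U$} if for every $t>0$ there is $\delta>0$ such that
\[
\sup_{p\in U}\sigma_p(\lfloor tq\rfloor)\le e^{-\delta q}\quad\text{for all large }q.
\]
It is \emph{resonant near $p$} if it is resonant on some neighborhood of $p$.

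\begin{lemma}\label{formal}
\emph{(1)} Resonance near $p$ is invariant under holomorphic conjugacies.

\emph{(2)} Let $M=M'\oplus M''$. If $M'$ is resonant near $p$, then so is $M$. The converse holds if $T''-1$ has an inverse that is uniformly bounded near $p$.
\end{lemma}

\begin{proof}
Suppose $TG=GT'$, where $G_p(\varphi)$ is holomorphic and invertible, and let $f\in\cE_K$. Then $\|Gf\|$ is comparable to $\|f\|$, and $\Pi_{2K}Gf-Gf$ is exponentially small in $K$ relative to $\|f\|$. This gives (1). The first part of (2) is clear, and the converse follows from $\|f''\|\le C\|Tf-f\|$.
\end{proof}

By (1), resonance makes sense for cocycles on holomorphic vector bundles. A bundle of rank zero is never resonant.

We call the family \emph{$\gamma$-slow} if $\|M_p^{(n)}\|_\eta\le Ce^{\gamma|n|}$ for all $n\in\Z$, with $C$ independent of $p$. Set
\begin{equation}\label{const}
\kappa=2\pi\eta,\qquad c=\frac{\kappa}{80D},\qquad \gamma=\frac{9^{-d}c}{4(D+1)}.
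\end{equation}
The result of this section is a unique continuation theorem. We write $B(p,r)$ for Euclidean balls in $\C^d$.

\begin{thm}\label{cont-thm}
If a family is $\gamma$-slow on $B(p_1,5r)$ and resonant on $B(p_1,r)$, then it is resonant on $B(p_1,2r)$.
\end{thm}

For the rest of the section the family is $\gamma$-slow. The $k$-th Fourier coefficient of $M^{(n)}$ is then at most $Ce^{\gamma|n|-\kappa|k|}$. Constants $C$, terms $o(q)$ and the meaning of ``large $q$'' are uniform in $p$.

\begin{lemma}\label{ann}
For large $K$ and each $p$, there is a polynomial $Q$ of degree $m=D(4K+1)$ such that $\max_{|z|=1}|Q(z)|=1$ and $\|\Pi_KQ(T)\|\le e^{-\kappa K/2}$.
\end{lemma}

\begin{proof}
Let $S=T^*$. The Fourier bounds give
\[
\|(1-\Pi_{2K})S^ng\|\le Ce^{\gamma n-\kappa K}\|g\|\qquad(g\in\cE_K,\ n\ge0).
\]
The Hilbert norm $|g|_*^2=\sum_{n\ge0}e^{-4\gamma n}\|S^ng\|^2$ is equivalent to $\|g\|$, and $|Sg|_*\le e^{2\gamma}|g|_*$. Let $\Pi$ be the projection onto $\cE_{2K}$ that is orthogonal for this norm, and let $S'=\Pi S|_{\cE_{2K}}$. For $g_n=S^ng$ we have
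\[
\Pi g_{n+1}-S'\Pi g_n=\Pi S(1-\Pi)g_n.
\]
By induction, $|S^ng-S'^ng|_*\le C(n+1)e^{2\gamma n-\kappa K}\|g\|$ for $g\in\cE_K$.

Let $R$ be the characteristic polynomial of $S'$, scaled to have maximum modulus one on the unit circle. It has degree $m$, its coefficients are at most one in modulus, and $R(S')=0$. Hence $\|R(S)\Pi_K\|\le Cm^2e^{2\gamma m-\kappa K}$. Since $2\gamma m\le\kappa K/4$, this is at most $e^{-\kappa K/2}$ for large $K$. Take for $Q$ the polynomial with conjugate coefficients and pass to adjoints.
\end{proof}

\begin{lemma}\label{sites}
Let $t<1/10$. For large $q$ and each $p$, there is a set $R_K\subset\Z$, a union of fewer than $2D$ blocks of $4K+1$ consecutive integers, such that
\begin{equation}\label{off}
|\hat f(k)|\le e^{-\kappa K/4}\|f\|+e^{\kappa K}\|Tf-f\|
\end{equation}
for all $f\in L^2$ and all $k\notin R_K$ with $|k|\le q/4$.
\end{lemma}

\begin{proof}
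Take $Q$ from Lemma \ref{ann}. We have $Q(T)(e_{-l}f)=e_{-l}\,Q(\rho^{-l}T)f$ and
\[
\|Q(\rho^{-l}T)f-Q(\rho^{-l})f\|\le\sum_{n\le m}\|T^nf-f\|\le e^{\kappa K/2}\|Tf-f\|.
\]
Applying $\Pi_K$ to $Q(T)(e_{-l}f)$, we obtain for $|k-l|\le K$
\[
|Q(\rho^{-l})|\,|\hat f(k)|\le e^{-\kappa K/2}\|f\|+e^{\kappa K/2}\|Tf-f\|.
\]
So \eqref{off} holds unless $|Q(\rho^{-l})|<e^{-\kappa K/4}$ for every $l$ with $|l-k|\le K$.

Suppose there were $2D$ such $k$ in $[-q/4,q/4]$, at mutual distances greater than $2K$. They would give $2D(2K+1)>m$ interpolation nodes, and Lemma \ref{lagr} would contradict $\max|Q|=1$. So a maximal family of such $k$ has fewer than $2D$ elements. Let $R_K$ be its $2K$-neighborhood.
\end{proof}

\subsection{Continuation in the parameter}

In the definition of resonance, $\delta$ may be much smaller than $t$. The next lemma shows that a rate depending only on $D$ and $\eta$ is nevertheless attained at many scales.

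\begin{lemma}\label{restore}
Let the family be resonant on $U$, and let $0<t<1/10$. There is a finite set $F\subset(0,t)$ such that, for all large $q$ and each $p\in U$,
\[
\sigma_p(\lfloor sq\rfloor)\le e^{-csq}\quad\text{for at least half of the }s\in F.
\]
\end{lemma}

\begin{proof}
Let $\epsilon=\min(1/(16D),1/(2\kappa))$ and $t_1=t$. For $1\le i\le8D$, let $\delta_i$ be the rate that resonance provides for $t_i$, and put $t_{i+1}=\epsilon\min(t_i,\delta_i)$. Write $K_i=\lfloor t_iq\rfloor$ and $K_*=K_{8D+1}$, and let
\[
F=\{13Dt_{i+1}:1\le i\le8D\}.
\]

Fix $p\in U$. Each block of $R_{K_*}$ meets at most two of the $8D$ sets $\{K_{i+1}<|k|\le K_i\}$. So at least half of these sets miss $R_{K_*}$. Fix such an index $i$ and put $K=K_{i+1}$. Choose $f\in\cE_{K_i}$ with $\|f\|=1$ and $\|Tf-f\|\le e^{-\delta_iq}\le e^{-2\kappa K}$. By \eqref{off} at scale $K_*$, we have $|\hat f(k)|\le2e^{-\kappa K_*/4}$ for all $|k|>K$. Hence $\|\Pi_Kf\|\ge1/2$.

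Now use Lemma \ref{sites} at scale $K$. Each block of $R_K$ meets at most three of the sets
\[
I_a=\{(2a-1)K<|k|\le(2a+1)K\},\qquad1\le a\le6D,
\]
all of which lie in $[-q/4,q/4]$. So some $I_a$ misses $R_K$, and $|\hat f(k)|\le2e^{-\kappa K/4}$ on it. Put $g=\Pi_{2aK}f$. Then $\|g\|\ge1/2$ and
\[
Tg-g=\Pi_{2aK}(Tf-f)+[T,\Pi_{2aK}]f.
\]
The modes of $f$ in $I_a$ contribute at most $CKe^{-\kappa K/4}$ to the commutator. The other modes are at distance at least $K$ from the cut, so they contribute at most $Ce^{-\kappa K}$. Therefore $\sigma_p(12DK)\le e^{-\kappa K/5}$ for large $q$. By \eqref{const}, this gives the claim for $s=13Dt_{i+1}$.
\end{proof}

\begin{lemma}\label{psh}
Let $K=\lfloor sq\rfloor$ with $s<1/10$. There is a plurisubharmonic function $u$ of $p$ (possibly $\equiv-\infty$) such that $u\le D\gamma K+o(q)$ and
\begin{equation}\label{comp}
D\ln\sigma_p(K)-o(q)\le u(p)\le\ln\max\bigl(\sigma_p(K),e^{-\kappa K}\bigr)+(D+1)\gamma K+o(q).
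\end{equation}
\end{lemma}

\begin{proof}
For $w\in\C^D$, let $I_pw\in\cE_K$ be the trigonometric polynomial with values $M_p^{(n)}(0)^{-1}w$ at the points $n\alpha$, $|n|\le K$. Define
\[
\Xi_p=(T_p-1)I_p:\C^D\to L^2,\qquad u(p)=\ln\|\Lambda^D\Xi_p\|.
\]
The map $p\mapsto\Xi_p$ is holomorphic, so $u$ is plurisubharmonic. By Lemma \ref{lagr}, both $\|I_p\|$ and $\|\Xi_p\|$ are at most $e^{\gamma K+o(q)}$, which gives the first bound. If $\tau$ is the least singular value of $\Xi_p$, then
\[
D\ln\tau\le u(p)\le\ln\tau+(D-1)\gamma K+o(q).
\]
Since $|w|=|I_pw(0)|\le\sqrt{2K+1}\,\|I_pw\|$, we have $\sigma_p(K)\le\sqrt{2K+1}\,\tau$. This proves the left inequality in \eqref{comp}.

For the right inequality, let $f$ realize $\sigma_p(K)$, and put $w=f(0)$ and $\beta=\max(\sigma_p(K),e^{-\kappa K})$. Treating the modes $|k|\le2K$ and $|k|>2K$ separately gives $\sup_\T|Tf-f|\le CK\beta$. Iterating along the orbit of $0$,
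\[
|f(n\alpha)-M^{(n)}(0)^{-1}w|\le CK^2e^{\gamma K}\beta\qquad(|n|\le K).
\]
By Lemma \ref{lagr}, $\|f-I_pw\|\le e^{\gamma K+o(q)}\beta$.

If this bound is at most $1/2$, then $|w|\ge e^{-\gamma K-o(q)}$ and $\|\Xi_pw\|\le e^{\gamma K+o(q)}\beta$. Hence $\tau\le e^{2\gamma K+o(q)}\beta$. If it exceeds $1/2$, the same estimate follows from $\tau\le\|\Xi_p\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cont-thm}]
It is enough to consider $t<1/10$. Take $F$ from Lemma \ref{restore} with $U=B(p_1,r)$. For each large $q$, Fubini's theorem gives $s\in F$ such that, with $K=\lfloor sq\rfloor$, we have $\sigma_p(K)\le e^{-cK}$ on at least half of $B(p_1,r)$ by volume.

If $p\in B(p_1,2r)$, then $B(p_1,r)\subset B(p,3r)\subset B(p_1,5r)$. The mean value inequality on $B(p,3r)$ and Lemma \ref{psh} give
\[
u(p)\le(D+1)\gamma K-\tfrac12\,9^{-d}cK+o(q)=-\tfrac14\,9^{-d}cK+o(q).
\]
By \eqref{comp}, $\sigma_p(\lfloor tq\rfloor)\le\sigma_p(K)\le e^{-\delta q}$ for large $q$, where $\delta=9^{-d}c\min F/(8D)$.
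\end{proof}

\section{Turning points of balanced families}

The three theorems are consequences of the following one.

\begin{thm}\label{main}
Let $P\subset\C^d$ be open and convex. Let $A_p(x)\in\SL(2,\C)$ be $1$-periodic in $x$, holomorphic on $P\times\{|\Im x|<Y\}$, and balanced for every $p\in P$. Let $P_0$ be a connected component of $\{p\in P:L(p)<\pi Y\}$, and let $\omega\ge1$ and $0<b_0<Y$.

Assume that for all $p$ in a nonempty open set $O\subset P_0$, the heights $\pm b_0$ are not turning points, there are exactly $2\omega$ turning points in $(-b_0,b_0)$, and these satisfy $\pi\sum|y_j(p)|=L(p)$.

Then for every $p\in P_0$ there is a set $S$ of $2\omega$ indices such that
\begin{equation}\label{rel}
\pi\sum_{j\in S}|y_j(p)|=L(p).
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
By Lemma \ref{count}, it suffices to show that no critical point under consideration is degenerate. Suppose $p_0$ is degenerate. By \eqref{h}, Theorem \ref{main} applies with $P$ as in Section \ref{schr} and $O=P\cap B(p_0,r)$ for small $r$.

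For \eqref{cont} we have $Y=\infty$ and $P_0=P$. Take $E=k^2$ with $\Im k=1$ and $\Re k\to+\infty$. The functions $w_\pm=u\pm u'/(ik)$ satisfy
\[
w_\pm'=\pm ikw_\pm\pm\frac{V}{2ik}(w_++w_-).
\]
In these variables the cocycle is $\diag(e^{ik},e^{-ik})+O(1/|k|)$, uniformly for $|\Im x|\le2$. So $L(E)\to1$, and the cocycle is eventually uniformly hyperbolic at every height $|y|\le1$. There is then no turning point with $|y_j|\le L(E)/\pi$, which contradicts \eqref{rel}.

For \eqref{lat}, write $p_0=(E_0,\lambda_0)$, so that $|E_0|\le2+|\lambda_0|\|v\|_0$. For small $\epsilon>0$, the segment $(E_0+i\epsilon,s\lambda_0)$, $0\le s\le1$, lies in $P$ and has an endpoint in $O$. Along it,
\[
L\le\ln(3+2|\lambda_0|\|v\|_0+\epsilon)<\pi Y.
\]
So the segment lies in $P_0$. At $s=0$ the cocycle is constant and has no turning points, which contradicts \eqref{rel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
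By Lemma \ref{count}, we must exclude a degenerate critical point $p_0$ of acceleration one. Suppose there is one, and apply Theorem \ref{main} as above with $\omega=1$. Let $\Sigma$ be the set of real $(E,\lambda)$ with $E$ in the spectrum, and let
\[
Z=\{p\in\R^2\cap\overline{P_0}:L(p)=0\}.
\]
This is a closed subset of $\Sigma$ containing $p_0$. We show that its points are critical and that it is open in $\Sigma$.

Let $p_1\in Z$. For small $r$, the convex set $P\cap B(p_1,r)$ meets $P_0$ and satisfies $L<\pi Y$, so it lies in $P_0$. By \eqref{rel}, as $p\to p_1$ in $P$ there are two turning points of $A_p$ that tend to $0$. If $p_1$ were subcritical, continuity, convexity and the quantization of slopes would make $L(p,\cdot)$ constant on a fixed interval around $0$. So $p_1$ is critical, with some acceleration $\omega'\ge1$.

Let $b$, $h$ and $\Phi$ be associated to $p_1$ as in Section \ref{deg}. Comparing \eqref{h} with \eqref{rel}, we get $h\le0$ on $P$ near $p_1$, with strict inequality if $\omega'>1$.

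Suppose $\Phi\not\equiv0$, and let $\Phi_n$ be its first nonzero homogeneous Taylor term at $p_1$. It has real coefficients, and $n\ge1$. Choose a real vector $e=(1,s)$ with $|s|\|v\|_0<1$ and $\Phi_n(e)\ne0$. Then $p_1+ze\in P$ whenever $\Im z>0$, and $\Re(\Phi_n(e)z^n)$ is positive on some ray in this half-plane. This contradicts $h\le0$. Hence $\Phi\equiv0$, and so $\omega'=1$.

For $p\in\Sigma$ near $p_1$ we now have $L(p,b)=2\pi b$, with slope $2\pi$ at $b$. If the acceleration of $p$ were $0$, we would get $L(p)>0$ and hence uniform hyperbolicity, which is impossible on $\Sigma$. So the acceleration is $1$, which gives $L(p)=0$ and $p\in Z$.

The spectra at couplings $\lambda$ and $\lambda'$ are compact and within Hausdorff distance $|\lambda-\lambda'|\|v\|_0$ of each other. The projection of $Z$ to the $\lambda$-axis is therefore both closed and open, so it contains $0$. But there are no critical energies at $\lambda=0$.
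\end{proof}

We are left with Theorem \ref{main}, whose proof occupies the rest of the paper.

\subsection{The dual bundle}

Let $A$ be balanced. For $-Y<a\le b<Y$, let $X_{a,b}$ be the Hilbert space of formal series $f=\sum f_ke_k$, $f_k\in\C^2$, with
\[
\|f\|^2=\sum_k|f_k|^2\min(e^{-4\pi ka},e^{-4\pi kb})<\infty.
\]
Thus $X_{y,y}=L^2(\T+iy)$ and $X_{a,b}=X_{a,a}+X_{b,b}$. Multiplication by $e_n$ on $X_{a,b}$ satisfies
\begin{equation}\label{shift}
\|e_n\|\le\max(e^{-2\pi na},e^{-2\pi nb}),\qquad n\in\Z.
\end{equation}
So the Fourier series of $A$ converges in operator norm. For $2\pi|\Im\varphi|<L(A)$, define
\[
\cD_\varphi f=Af-e^{2\pi i\varphi}f(\cdot+\alpha),\qquad\cV_{a,b}(\varphi)=\ker\bigl(\cD_\varphi:X_{a,b}\to X_{a,b}\bigr).
\]

\begin{lemma}\label{index}
If $a<b$ are not turning points, then $\cD_\varphi$ is surjective on $X_{a,b}$, and $\dim\cV_{a,b}(\varphi)$ is the number of turning points in $(a,b)$. If $y\in(a,b)$ is not a turning point, then $\cV_{a,b}=\cV_{a,y}\oplus\cV_{y,b}$.
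\end{lemma}

\begin{proof}
Let $y$ be any height that is not a turning point. Since $L(A,y)\ge L(A)>0$, we have \eqref{diag}. Let $\Theta$ denote translation by $\alpha$. On $X_{y,y}$,
\[
B(\cdot+\alpha)^{-1}\cD_\varphi B=\diag\bigl(\mu-e^{2\pi i\varphi}\Theta,\ \mu^{-1}-e^{2\pi i\varphi}\Theta\bigr).
\]
By unique ergodicity, $\mu^{-1}\Theta$ and $\Theta^{-1}\mu^{-1}$ have spectral radius $e^{-L(A,y)}$. So for $0\le s\le1$ the operators
\[
\diag\bigl(\mu-se^{2\pi i\varphi}\Theta,\ s\mu^{-1}-e^{2\pi i\varphi}\Theta\bigr)
\]
are invertible. In particular $\cD_\varphi$ is invertible on $X_{y,y}$.

All of these operators, and $B$, commute modulo compact operators with the projection onto the modes $k\ge0$. Deforming to $s=0$ and using the Toeplitz index theorem, we see that the compression of $\cD_\varphi$ to the modes $k\ge0$ of $X_{y,y}$ is Fredholm of index $-\deg\mu=\partial_yL(A,y)/2\pi$. The compression to the modes $k<0$ has the opposite index.

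The space $X_{a,b}$ is the orthogonal sum of the modes $k\ge0$ of $X_{b,b}$ and the modes $k<0$ of $X_{a,a}$. The off-diagonal blocks of $\cD_\varphi$ are compact, because those of each $e_n$ have finite rank. So $\cD_\varphi$ is Fredholm on $X_{a,b}$, and its index is the number of turning points in $(a,b)$. It is surjective because it is surjective on $X_{a,a}$ and on $X_{b,b}$.

Finally, $X_{a,y}\cap X_{y,b}=X_{y,y}$, where $\cD_\varphi$ is injective. Thus $\cV_{a,y}\cap\cV_{y,b}=0$, and counting dimensions gives the last claim.
\end{proof}

Now let $A_p$ be as in Theorem \ref{main}, fix $p_0\in P$, and fix $\eta>0$ with $2\pi\eta<L(p_0)$. If $a$ and $b$ are not turning points at $p_0$, they are not turning points nearby. The spaces $\cV_{a,b}$ are then the kernels of a holomorphic family of surjective Fredholm operators. They form a holomorphic vector bundle over the product of a ball around $p_0$ and an annulus containing $\{|\Im\varphi|\le\eta\}/\Z$. This base is Stein and has the homotopy type of a circle, so the bundle is holomorphically trivial \cite{Gr}.

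Since $\cD_\varphi(e_1f)=e_1\cD_{\varphi+\alpha}f$, multiplication by $e_1$ maps $\cV_{a,b}(\varphi+\alpha)$ isomorphically onto $\cV_{a,b}(\varphi)$. In a holomorphic frame, this map is a cocycle $M_p(\varphi)$ as in Section \ref{dyn}.

Say that a cocycle has \emph{rates in $[r,r']$} if $\|M_p^{(n)}\|_\eta\le C\max(e^{nr},e^{nr'})$ for all $n\in\Z$, uniformly for $p$ near $p_0$. By \eqref{shift}, $\cV_{a,b}$ has rates in $[-2\pi b,-2\pi a]$. Rates change sign on the dual bundle and add under tensor products. If $\pm b$ are not turning points, we put
\[
\cU_b=\cV_{0,b}\oplus\cV_{-b,0}^*.
\]

\begin{lemma}\label{split}
For each set $S$ of $2\omega$ indices with $|y_j(p_0)|<b$, let $r_S=-2\pi\sum_{j\in S}|y_j(p_0)|$. Let $\epsilon>0$. Near $p_0$, the bundle $\Lambda^{2\omega}\cU_b$ is a direct sum of invariant holomorphic subbundles, one for each value $r$ taken by $r_S$. The subbundle for $r$ has rank $\#\{S:r_S=r\}$ and rates in $[r-\epsilon,r+\epsilon]$.
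\end{lemma}

\begin{proof}
Cut $(0,b)$ and $(-b,0)$ at finitely many heights that are not turning points of $p_0$. Do this so that every piece containing a turning point contains only one distinct turning point and has length less than $\epsilon/(4\pi\omega)$. Split $\cU_b$ accordingly by Lemma \ref{index}, expand the exterior power of the direct sum, and group the terms by the value of $r_S$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first construct a resonant bundle over $O$, and then continue it to $P_0$.

\smallskip
\emph{Step 1: resonance on $O$.}
Replace $O$ by a small ball, and fix $\eta$ with $2\pi\eta<\inf_OL$. Over $O$, the bundle $\Lambda^{2\omega}\cU_{b_0}$ has rank one, so its cocycle $M_p(\varphi)$ is scalar. By Lemma \ref{split} and the hypothesis, for each $p\in O$,
\[
\frac1n\ln|M_p^{(n)}|\to-2L(p)\quad\text{uniformly on }|\Im\varphi|\le\eta.
\]
So the mean of $\ln|M_p|$ equals $-2L(p)$ on every horizontal circle. It follows that $M_p$ has degree zero, and $M_p=e^{\psi_p}$ with $\psi$ holomorphic in $(p,\varphi)$ and periodic in $\varphi$. The mean $\hat\psi_p(0)$ is holomorphic in $p$ and has real part $-2L(p)$.

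The function $L$ is pluriharmonic on the convex set $P$. Hence $\zeta(p)=e^{-\hat\psi_p(0)}$ extends holomorphically to $P$, with
\[
|\zeta(p)|=e^{2L(p)}.
\]
From now on, $\cW_b$ denotes the bundle $\Lambda^{2\omega}\cU_b$ with its cocycle multiplied by $\zeta(p)$.

We claim that $\cW_{b_0}$ is resonant near every point of $O$. Put
\[
g=\sum_{0<|k|<q}\frac{\hat\psi_p(k)}{1-\rho^k}\,e_k,\qquad f=e^g.
\]
Locally uniformly in $p$, we have $|\hat\psi_p(k)|\le Ce^{-2\pi\eta|k|}$. Also $|1-\rho^k|\ge1/q$ for $0<|k|<q$. Dominated convergence gives $\|g\|_{\eta/2}=o(q)$, so $\|f^{\pm1}\|_{\eta/2}\le e^{o(q)}$. On the real line,
\[
Tf=f\exp\Bigl(\sum_{|k|\ge q}\hat\psi_p(k)e_k\Bigr)=f\bigl(1+O(e^{-2\pi\eta q})\bigr).
\]
Moreover $\|f-\Pi_Kf\|\le e^{-\pi\eta K+o(q)}$. Using $\Pi_Kf$ with $K=\lfloor tq\rfloor$ in the definition of $\sigma_p(K)$ proves the claim.

\smallskip
\emph{Step 2: the center.}
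Call $b$ \emph{admissible} at $p_0\in P_0$ if $L(p_0)/\pi<b<Y$ and $\pm b$ are not turning points of $p_0$. Admissible heights exist by the definition of $P_0$, and they remain admissible near $p_0$.

Fix such a $b$ and put $\eta=L(p_0)/(4\pi)$. Let $D$ be the number of sets $S$ of $2\omega$ indices that satisfy \eqref{rel} at $p_0$. Such sets involve only turning points in $(-b,b)$. Apply Lemma \ref{split} with $\epsilon$ small, and use the continuity of $|\zeta|$. On a small ball around $p_0$ we obtain an invariant splitting
\[
\cW_b=\cW^c\oplus\cW^h.
\]
Here $\cW^c$ corresponds to $r_S=-2L(p_0)$ and has rank $D$. If $D\ge1$, we can make it $\gamma$-slow with $\gamma$ as in \eqref{const}, because $D$ and $\eta$ do not depend on $\epsilon$.

Each summand of $\cW^h$ has rates in an interval not containing $0$. By a Neumann series, $T-1$ has a uniformly bounded inverse on $\cW^h$. By Lemma \ref{formal}, $\cW_b$ is resonant near a point of this ball if and only if $\cW^c$ is.

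If $b<b'$ are both admissible, then $\cW_b$ is a direct summand of $\cW_{b'}$. Every term of the complement involves a turning point with $|y_j|>L(p_0)/\pi$, so it has negative rates. Therefore resonance of $\cW_b$ near $p_0$ does not depend on the admissible $b$. Let $G$ be the set of $p_0\in P_0$ at which it holds.

\smallskip
\emph{Step 3: continuation.}
The set $G$ is open. It contains $O$ by Step 1, since $\cW_{b_0}$ is a direct summand of $\cW_b$ for $b\ge b_0$.

Let $p_0\in P_0$ lie in the closure of $G$. Choose $R$ such that the splitting of Step 2 holds, and $b$ stays admissible, on $B(p_0,3R)$. Choose $p_1\in G$ with $|p_1-p_0|<R/2$. Then $\cW^c$ is resonant on $B(p_1,2^{-n}R)$ for some $n\ge1$. In particular $D\ge1$.

Apply Theorem \ref{cont-thm} successively with $r=2^{-n}R,\dots,R/2$. This is allowed because $B(p_1,5R/2)\subset B(p_0,3R)$. We find that $\cW^c$ is resonant on $B(p_1,R)$, which contains $p_0$. So $p_0\in G$.

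Since $P_0$ is connected, $G=P_0$. We have just seen that $D\ge1$ at every point of $G$, and this is \eqref{rel}. \qed

\begin{rem}
The condition $L<\pi Y$ serves only to keep the $2\omega$ turning points in \eqref{rel} inside the strip. For $\omega=1$, the proof of Theorem \ref{thm3} keeps them near the real axis by moving along the spectrum. For $\omega\ge2$ and $Y<\infty$, one of them may reach the boundary of the strip before the coupling reaches zero. This is the only obstacle to proving Theorem \ref{thm2} for all analytic potentials and all couplings outside a countable set, and we expect that statement to be true.
\end{rem}

\end{document}
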